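\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{prp}[subsubsection]{Proposition}
\newtheorem*{Thm}{Theorem}
\newtheorem*{Crl}{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[subsubsection]{Definition}

\newcommand{\bs}{\backslash}
\newcommand{\wt}{\widetilde}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bT}{\overline{\mathcal{T}}}
\newcommand{\bM}{\overline{\mathcal{M}}}
\newcommand{\cross}{\pitchfork}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\title{Aspherical quotients of augmented Teichm\"uller spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hinich and Vaintrob showed that the quotient of the augmented Teichm\"uller
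space $\bT_{g,n}$ by a finite index subgroup of the modular group is a complex
orbifold. We prove that the universal covering of this orbifold is a
contractible complex manifold as soon as the ramification along every boundary
divisor is at least $600$. The bound does not depend on $g$ or $n$, and there
is no divisibility condition. It follows that $\bM_{g,n}$ has a cofinal family
of finite ramified coverings that are aspherical projective manifolds, and that
it has the rational cohomology of the modular group modulo $k$-th powers of
Dehn twists for every $k\ge600$. For $g\ge1$ the bound cannot be lowered
below $6$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Augmented Teichm\"uller spaces}
Let $S$ be an oriented surface of genus $g$ with $n$ punctures, where
$2g-2+n>0$. We write $\Gamma$ for its pure mapping class group, $\cT$ for its
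Teichm\"uller space and $\xi=3g-3+n$ for the complex dimension of $\cT$. The
augmented Teichm\"uller space $\bT\supset\cT$ parametrizes marked stable
curves, and $\Gamma\bs\bT$ is the Deligne--Mumford compactification
$\bM_{g,n}$.

The main theorem of Hinich and Vaintrob~\cite{HV} concerns a finite index
subgroup $G\subset\Gamma$. It puts on $G\bs\bT$ a complex orbifold structure
$[G\bs\bT]$, functorial in $G$. It also provides a finite index subgroup
$G'\subset G$ for which $[G'\bs\bT]$ is a manifold.

These statements leave the homotopy type of the quotients undetermined. The
open part $[G\bs\cT]$ is aspherical, because $\cT$ is contractible. Adding the
boundary can destroy this property: $\bM_{g,n}$ itself is simply connected. We
show that asphericity survives whenever the ramification along the boundary
reaches an absolute constant.

\subsection{Results}
Let $D_\alpha$ be the Dehn twist about a curve $\alpha$. For a subgroup
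$G\subset\Gamma$, let $k_G(\alpha)$ be the least $k\ge1$ such that
$D_\alpha^k\in G$. This is the ramification index of $[G\bs\bT]$ along the
divisor where $\alpha$ is pinched. The elements $D_\alpha^{k_G(\alpha)}$
generate a normal subgroup $N_G$ of $G$.

The following theorem collects~\ref{prp:manifold}, \ref{prp:strata}
and~\ref{thm:aspherical}.

\begin{Thm}
Let $G\subset\Gamma$ be a subgroup, of finite or infinite index, such that
$600\le k_G(\alpha)<\infty$ for every curve $\alpha$.
\begin{itemize}
\item[(i)] The space $X_G=N_G\bs\bT$ is a contractible complex manifold. For
every multicurve, the image in $X_G$ of the locus where it is pinched is a
contractible closed submanifold.
\item[(ii)] The group $G/N_G$ acts on $X_G$ holomorphically and properly
discontinuously. If $G$ has finite index, then $[G\bs\bT]$ is the quotient
orbifold of this action.
\end{itemize}
For arbitrary finite index subgroups the following holds.
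\begin{itemize}
\item[(iii)] Every finite index subgroup of $\Gamma$ contains a finite index
subgroup $G'$ such that $[G'\bs\bT]$ is an aspherical projective manifold. If
$g\ge2$, one can also arrange that its universal covering is Stein and
diffeomorphic to $\R^{2\xi}$.
\end{itemize}
\end{Thm}

Thus the atlas of~\cite{HV} can be replaced by one global contractible chart,
and the manifolds produced there can be taken aspherical. The Stein property
in~(iii) is deduced from work of Eyssidieux and Funar~\cite{EF2}.

Let $\Gamma[k]$ be the subgroup generated by the $k$-th powers of all Dehn
twists.

\begin{Crl}
For every $k\ge600$ the group $\Gamma/\Gamma[k]$ acts properly and cocompactly
on a contractible complex manifold of dimension $\xi$. It is a rational
Poincar\'e duality group of dimension $2\xi$, and
$$H^*(\Gamma/\Gamma[k];\Q)\cong H^*(\bM_{g,n};\Q).$$
\end{Crl}

\subsection{The case $g=1$, $n=1$}\label{ss:torus}
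Here $\bT$ is the upper half-plane with its rational boundary points added.
The group $\Gamma[k]$ acts through the normal closure of $z\mapsto z+k$ in
$\mathrm{PSL}_2(\Z)$, whose quotient is the triangle group $(2,3,k)$. So
$\Gamma[k]\bs\bT$ is a sphere for $k\le5$, the complex line for $k=6$ and a
disk for $k\ge7$.

The sphere persists for all $g\ge1$ and all $n$, see~\ref{prp:small}. The least
constant that can replace $600$ in the theorem therefore lies between $6$ and
$600$. It is natural to ask whether it equals $6$. We have not been able to
decide this.

\subsection{Earlier work}
The existence of smooth quotients goes back to Looijenga~\cite{Loo} and
Boggi--Pikaart~\cite{BP}. The closest later work is that of Eyssidieux and
Funar on the orbifold with constant ramification $k$. Using quantum
representations, they show that it is a finite quotient of a manifold for odd
$k\ge5$~\cite{EF1}, and that its universal covering is Stein for odd $k\ge7$
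and $g\ge2$~\cite[\S1.5]{EF2}. They also treat certain even ramification
patterns. For $g\ge2$ and sufficiently divisible $k$ they prove that
$H^2(\Gamma/\Gamma[k];\R)\ne0$~\cite[\S1.7]{EF2}. The corollary determines this
cohomology in all degrees. To our knowledge, contractibility of the universal
covering was known only in special low-dimensional cases, such as the ball
quotient with $(g,n,k)=(0,5,5)$. See~\cite{DM}, and~\cite{Pan} for related
aspherical surfaces.

Dahmani~\cite{Dah} studied presentations of $\Gamma[k]$ for $k$ a multiple of a
constant depending on $S$. In the same range, $\Gamma/\Gamma[k]$ was shown to
be acylindrically and hierarchically hyperbolic~\cite{DHS,BHMS}. We do not use
these results, but we borrow two ideas from that literature. The first is to
exhaust a group by amalgams, as in the windmills of~\cite{DGO,Dah,CMM,BDD}. The
second is to simplify a path of curves by rotating its tail, as in~\cite{DHS}.

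\subsection{Description of the paper}
Section~\ref{sec:angles} defines the angle between two curves as seen from a
third. Twists about curves disjoint from $\beta$ can together produce unbounded
twisting about $\beta$. For this reason we define angles by means of paths,
which can be rotated, and not by twisting numbers alone.

Section~\ref{sec:groups} is the core of the paper. It builds a group generated
by large powers of twists one orbit of curves at a time, each step being an
amalgam. The induction on subsurfaces loses nothing in the constants, which is
why the bound is uniform.

In Section~\ref{sec:topology} we show that none of these steps changes the weak
homotopy type of the quotient of $\bT$. Section~\ref{sec:complex} adds the
complex structure and derives the results stated above.

\section{Twisting numbers and angles}\label{sec:angles}

This section contains all the surface topology that we need. Its outcome is
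the list of inequalities in~\ref{lem:angles} and~\ref{lem:add}.

A \emph{curve} is an isotopy class of essential non-peripheral simple closed
curves. We fix a complete hyperbolic metric of finite area on $S$ and represent
curves by geodesics. We write $\alpha\cross\beta$, and say that the curves
\emph{cross}, if $i(\alpha,\beta)>0$. Otherwise we write $\alpha\perp\beta$; in
particular $\alpha\perp\alpha$. A \emph{multitwist} is a product, possibly
trivial, of powers of twists about the components of a multicurve.

\subsection{Twisting numbers}
Let $\wt\gamma$ be a lift of a curve $\gamma$ to the hyperbolic plane, and let
$\varphi$ generate its stabilizer in $\pi_1(S)$. A lift of another curve that
crosses $\wt\gamma$, taken modulo $\varphi$, is an arc in the annular covering.
In the annular complex of Masur and Minsky~\cite[\S2.4]{MM}, the distance
between two distinct such arcs $a,b$ is $1+|a\cdot b|$. Here $|a\cdot b|$ is
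the number of translates $\varphi^sb$ that cross $a$.

For $v,w\cross\gamma$, let $d_\gamma(v,w)$ be the diameter of the set of arcs
coming from $v$ and $w$. These numbers are $\Gamma$-invariant and satisfy the
triangle inequality, and $d_\gamma(v,w)\le1$ if $v\perp w$.

Let $\wt\delta\ne\wt\gamma$ be a lift of a curve $\delta\perp\gamma$. Its
\emph{shadow} is the closed interval of the circle at infinity that it cuts off
on the side away from $\wt\gamma$. Since $\delta$ is simple, the shadow is
disjoint from its nontrivial translates under $\varphi$.

\begin{lem}\label{lem:twist}
Let $z$ be a multitwist on a multicurve containing $\gamma$, and let $e\in\Z$
be the exponent of $D_\gamma$ in $z$. Then $|e|\le d_\gamma(v,zv)\le|e|+3$ for
all $v\cross\gamma$.
\end{lem}

\begin{proof}
Let $a$ be a lift of $v$ crossing $\wt\gamma$. Let $I'$ and $I''$ be the
shadows of the lifts of the multicurve that $a$ meets just before and just
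after $\wt\gamma$. For a suitable choice of the generator $\varphi$, some lift
$\wt z$ of $z$ commutes with $\varphi$, preserves $I'$ and sends $I''$ to
$\varphi^eI''$. So the geodesic $\wt za$ has its ends in $I'$ and
$\varphi^eI''$, while $\varphi^sa$ has its ends in $\varphi^sI'$ and
$\varphi^sI''$.

These two lines cross if $s$ is strictly between $0$ and $e$. They do not cross
if $s$ is outside the closed interval between $0$ and $e$. The distance between
the two arcs thus lies between $|e|$ and $|e|+2$. Every arc of $zv$ arises in
this way, and two arcs of $v$ are at distance at most $1$.
\end{proof}

The next lemma adapts Leininger's proof, recorded in~\cite{Man}, of Behrstock's
inequality~\cite{Beh}.

\begin{lem}\label{lem:window}
Let $v,\alpha\cross\beta$, and suppose that $2i(v,\alpha)<3i(v,\beta)$. There
is a curve $w\cross\beta$ such that $d_\gamma(v,w)\le6$ and
$d_\gamma(w,\alpha)\le6$ for all $\gamma\perp\beta$ for which these numbers are
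defined.
\end{lem}

\begin{proof}
The curve $\beta$ cuts $v$ into $i(v,\beta)$ arcs. The unions of two
consecutive arcs cover $v$ twice. Hence some lift of $v$ has a segment $J$ that
meets three consecutive lifts $\wt\beta',\wt\beta,\wt\beta''$ of $\beta$, ends
on the outer two, and crosses at most two lifts of $\alpha$ in its interior.
Let $s'$ and $s''$ be the images in $S$ of the two halves of $J$. Let $I'$ and
$I''$ be the shadows of $\wt\beta'$ and $\wt\beta''$ with respect to
$\wt\beta$.

Suppose first that each of $s',s''$ has both ends on one side of $\beta$. Keep
their junction at the midpoint of $J$, and join the two remaining ends by a
disjoint arc across a thin collar of $\beta$. This gives a simple closed curve
$w$ with a lift $c$ that crosses $\wt\beta',\wt\beta,\wt\beta''$.

Otherwise we may assume that $s'$ has its ends on opposite sides of $\beta$.
Close it up across the collar to get $w$. A lift $c$ of $w$ crosses
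$\wt\beta'$, then $\wt\beta$, and then some lift $\wt\beta'''$. By twisting the
closing arc, we can make $\wt\beta'''$ equal to $\wt\beta''$ or place it
between $\wt\beta''$ and its next translate. Enlarge $I''$ to the smallest
interval on its side of $\wt\beta$ that also contains the shadow of
$\wt\beta'''$. It is still disjoint from its translates.

In both cases $w$ forms no bigon with $\beta$, so it is a curve crossing
$\beta$. Straightening its lifts does not change which lifts of $\beta$ they
cross.

Take $\gamma=\beta$, and let $b$ be a lift of $v$ or $\alpha$ crossing
$\wt\beta$. The line $c$ has its ends in $I'$ and $I''$. At most one translate
of $b$ has an end in $I'$, and at most one has an end in $I''$. Any other
translate that crosses $c$ separates $I'$ from $I''$, so it crosses the
interior of $J$. Hence $|c\cdot b|\le2+2=4$. Every arc of $w$ is within
distance $1$ of $c$, and the bound $6$ follows.

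Now let $\gamma\perp\beta$ be different from $\beta$, and let $c$ be any lift
of $w$ crossing $\wt\gamma$. Then $\wt\gamma$ separates two consecutive lifts
of $\beta$ along $c$, and these are joined by a lift of $s'$ or $s''$. Repeat
the count with this segment in place of $J$, and with the shadows of these two
lifts with respect to $\wt\gamma$. We again get $|c\cdot b|\le4$.
\end{proof}

\subsection{Twist systems}\label{ss:systems}

\begin{dfn}
A \emph{twist system} is a set $\cK$ of curves together with integers
$k_\alpha\ge600$, $\alpha\in\cK$, such that the group $N(\cK)$ generated by the
elements $t_\alpha=D_\alpha^{k_\alpha}$ preserves both $\cK$ and the function
$k$.
\end{dfn}

Thus $ft_\alpha f^{-1}=t_{f\alpha}$ for $f\in N(\cK)$. For a curve $u$ and for
$\beta\in\cK$ we have the twist systems
$$\cK^u=\{\gamma\in\cK:\gamma\perp u\},\qquad
\cK_\beta=\cK^\beta\setminus\{\beta\}.$$
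We call $\cK_\beta$ \emph{smaller} than $\cK$, and likewise $\cK^u$ if
$\cK^u\neq\cK$. There is no infinite sequence of successively smaller systems.
Indeed, passing to $\cK_\beta$ lowers the largest size of a multicurve in the
system. Passing to $\cK^u\ne\cK$ does not raise that size, and it strictly
shrinks the essential subsurface filled by the system. So we may argue by
induction on $\cK$.

A multitwist is \emph{central} for $\cK$ if its curves neither belong to $\cK$
nor cross a curve of $\cK$. It then commutes with $N(\cK)$.

\subsection{Angles}

\begin{dfn}
A \emph{$\cK$-path} of length $\ell$ is a sequence of curves
$w_0,\dots,w_\ell$ of $S$ such that $d_\gamma(w_{s-1},w_s)\le6$ whenever
$\gamma\in\cK$ crosses both $w_{s-1}$ and $w_s$.

If $\gamma\in\cK$ and $\gamma\perp w_s$, we may apply a power of $t_\gamma$ to
$w_s,\dots,w_\ell$. This operation is called a \emph{rotation}. It fixes $w_s$,
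so it produces a $\cK$-path with the same length and the same first vertex.

For $\beta\in\cK$ and $v,w\cross\beta$, the \emph{angle}
$\angle_\beta(v,w)\in\{0,1,\dots,\infty\}$ is the least length of a
$\cK^\beta$-path from $v$ to $w$ all of whose vertices cross $\beta$.
\end{dfn}

Every $\cK$-path is a $\cK^\beta$-path. So a $\cK$-path whose vertices cross
$\beta$ has length at least the angle between its ends. Any statement about
$\angle_\beta(v,w)$ will include the assertion that $v$ and $w$ cross $\beta$.

\begin{lem}\label{lem:angles}
Let $\beta\in\cK$.
\begin{itemize}
\item[(i)] Angles are symmetric, $N(\cK)$-invariant and satisfy the triangle
inequality. For $v,w\cross\beta$ we have $\angle_\beta(v,w)\le1$ if $v\perp w$,
or if $w=zv$ with $z$ central.
\item[(ii)] If $\angle_\beta(v,\alpha)>2$, then
$2i(v,\alpha)\ge3i(v,\beta)$.
\item[(iii)] If $\alpha\in\cK$ and $\angle_\beta(\alpha,v)>2$, then
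$v\cross\alpha$ and $\angle_\alpha(\beta,v)\le2$.
\item[(iv)] For any curves $v,w$, only finitely many $\gamma\in\cK$ satisfy
$\angle_\gamma(v,w)>4$. If $m\ge1$ of them cross pairwise, then
$i(v,w)\ge(3/2)^m$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) follows from the definitions and Lemma~\ref{lem:twist}. Part (ii) is
the contrapositive of Lemma~\ref{lem:window}, applied to the path
$v,w,\alpha$. In (iii), part (ii) gives $2i(v,\alpha)\ge3i(v,\beta)>0$. Hence
$2i(v,\beta)<3i(v,\alpha)$, and we apply (ii) with $\alpha$ and $\beta$
exchanged.

Each $\gamma$ in (iv) satisfies $1\le i(v,\gamma)\le\frac23i(v,w)$. Suppose
that two of them, $\gamma$ and $\delta$, cross. If $\angle_\gamma(v,\delta)$
and $\angle_\delta(v,\gamma)$ were both at most $2$, then
$\angle_\gamma(\delta,w)$ and $\angle_\delta(\gamma,w)$ would both exceed $2$,
contrary to (iii). By (ii), one of $i(v,\gamma)$ and $i(v,\delta)$ is therefore
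at least $3/2$ times the other. This gives the estimate. It also shows that the
curves $\gamma$ with a given value of $i(v,\gamma)$ form a multicurve, which
proves finiteness.
\end{proof}

We refer to (iii) as the \emph{Behrstock inequality}. It implies that a path
must spend separate portions of its length on two crossing curves.

\begin{lem}\label{lem:add}
Let $\gamma,\delta\in\cK$ cross, and let $w_0,\dots,w_\ell$ be a $\cK$-path
whose vertices cross both. If $a=\angle_\gamma(w_0,\delta)$ and
$b=\angle_\delta(\gamma,w_\ell)$ exceed $2$, then $\ell\ge a+b-5$.
\end{lem}

\begin{proof}
By the Behrstock inequality, $\angle_\gamma(\delta,w_\ell)\le2$. Let $s\ge1$ be
the least index with $\angle_\gamma(\delta,w_s)\le2$. Then $s\ge a-2$. By the
same inequality, $\angle_\delta(\gamma,w_{s-1})\le2$, so $\ell-s+1\ge b-2$.
\end{proof}

\section{Groups generated by powers of twists}\label{sec:groups}

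Here we describe $N(\cK)$ as an iterated amalgam. The description is proved
together with two statements about the action on curves, which make the
induction work.

\subsection{The structure theorem}

\begin{thm}\label{thm:structure}
Let $\cK$ be a twist system, let $N=N(\cK)$, and let $u$ be any curve.
\begin{itemize}
\item[(i)] If $f\in N$ and $fu\perp u$, then $f\in N(\cK^u)$.
\item[(ii)] Let $f\in N$ and let $z$ be central. Every $\cK$-path of length
less than $100$ from $u$ to $zfu$ can be turned by rotations into a path from
$u$ to $zu$.
\item[(iii)] There are a countable ordinal $\lambda$ and an increasing chain
$(N_j)_{j\le\lambda}$ from $N_0=N(\cK^u)$ to $N_\lambda=N$, with unions at
limit ordinals, such that
$$N_{j+1}=N_j*_{H_j}\bigl(H_j\times\langle t_{\alpha_j}\rangle\bigr).$$
Here $\alpha_j\in\cK$, and $H_j\subset N_j$ fixes $\alpha_j$. If a positive
power of $f\in N_{j+1}$ is a multitwist, then $f$ fixes a vertex of the
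Bass--Serre tree of this amalgam.
\end{itemize}
\end{thm}

The proof takes up the rest of the section. We assume the theorem, for all
curves $u$, for the systems smaller than $\cK$. We may also assume that
$\cK^u\ne\cK$, since otherwise there is nothing to prove. The inductive
hypothesis is used in the next lemma and at the start of the proof
of~\ref{lem:cross}.

\begin{lem}\label{lem:rot}
Let $\beta\in\cK$, $h\in N(\cK_\beta)$ and $e\ne0$, and let $z$ be central for
$\cK$. Then $\angle_\beta(v,zt_\beta^ehv)\ge100$ for all $v\cross\beta$.
\end{lem}

\begin{proof}
Suppose that a path of length at most $99$ realizes this angle. It is a
$\cK_\beta$-path, and $zt_\beta^e$ is central for $\cK_\beta$.
By~\ref{thm:structure}(ii), rotations about curves of $\cK_\beta$ turn it into
a path from $v$ to $zt_\beta^ev$. These rotations fix $\beta$, so the result is
still a $\cK^\beta$-path whose vertices cross $\beta$. Thus
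$d_\beta(v,zt_\beta^ev)\le6\cdot99<600$, contradicting
Lemma~\ref{lem:twist}.
\end{proof}

\subsection{The inductive construction}
We choose curves $\alpha_j$ by transfinite induction. Given $\alpha_p$ for all
$p<j$, put
$$N_j=\langle N(\cK^u),\,t_{\alpha_p}:p<j\rangle,\qquad
W_j=N_j\cdot\bigl(\cK^u\cup\{\alpha_p:p<j\}\bigr).$$
The group $N_j$ is generated by the $t_\gamma$ with $\gamma\in W_j$. Every
curve of $\cK\setminus W_j$ crosses every curve of $N_ju$. We stop when
$W_j=\cK$. Otherwise we shall choose $\alpha_j\in\cK\setminus W_j$ and put
$$H_j=\langle t_\gamma:\gamma\in W_j,\ \gamma\perp\alpha_j\rangle
\subset N(\cK_{\alpha_j}).$$

Let $\Theta_j$ be the Bass--Serre tree of the abstract amalgam
$N_j*_{H_j}(H_j\times\langle t_{\alpha_j}\rangle)$, which maps onto $N_{j+1}$.
We call $j$ the \emph{level} of this tree. Its vertices are of two kinds.
\begin{itemize}
\item The vertices $fN_j$ are \emph{blocks}, and $o=N_j$ is the \emph{root}.
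The block $fN_j$ is labelled by all the curves of $fN_ju$, its \emph{base
curves}.
\item The vertices $f(H_j\times\langle t_{\alpha_j}\rangle)$ are \emph{apexes}.
Such a vertex is labelled by the curve $f\alpha_j$, and we denote it by its
label.
\end{itemize}
A \emph{branch} at an apex is a component of its complement in $\Theta_j$.

\begin{dfn}
A curve $\nu$ is \emph{$b$-reduced at level $p$} if $\angle_\gamma(\nu,v)\ge b$
whenever $\gamma$ is an apex of $\Theta_p$ crossing $\nu$ and $v$ is a base
curve of a branch at $\gamma$ that does not contain $o$.
\end{dfn}

This property is invariant under $N_p$. The construction will satisfy the
following conditions for every $j$.
\begin{itemize}
\item[(W1)] $\angle_\beta(u,\alpha_j)\le6$ for all $\beta\in\cK\setminus W_j$
crossing $\alpha_j$.
\item[(W2)] $\alpha_j$ is $34$-reduced at all levels $p<j$.
\item[(W3)] If $v,v'$ label vertices in different branches at an apex $\gamma$
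of $\Theta_j$, then $\angle_\gamma(v,v')\ge72$. If both vertices are within
distance two of $\gamma$, then $\angle_\gamma(v,v')\ge76$.
\item[(W4)] The map from the amalgam to $N_{j+1}$ is an isomorphism.
\end{itemize}
By (W3), distinct apexes of one tree cross. From now on we assume these
conditions at all levels below $j$.

\subsubsection{Height}
An element $f\in N_j\setminus N_0$ lies in $N_{p+1}\setminus N_p$ for a unique
$p<j$. With $t=t_{\alpha_p}$, it has a reduced expression
$$f=f_0t^{e_1}f_1\cdots t^{e_m}f_m,\qquad f_s\in N_p,\quad e_s\ne0.$$
The \emph{apexes of $f$} are the apexes
$\gamma_s=f_0t^{e_1}\cdots f_{s-1}\alpha_p$ on the geodesic of $\Theta_p$ from
$o$ to $fo$. The \emph{height} of $f$ is the pair $(p,m)$, ordered
lexicographically. Elements of $N_0$ have the lowest height. Heights are well
ordered.

Put $\tau_s=t_{\gamma_s}^{-e_s}$. Then $\tau_sf$ is obtained from $f$ by
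deleting one syllable. So $\tau_sf$ and $f_0$ both have smaller height than
$f$.

If $\alpha_q$ satisfies (W2) and $\gamma$ is an apex of $f\in N_q$, then
\begin{equation}\label{eq:red}
\angle_\gamma(\alpha_q,fu)\ge34\ \text{ if }\gamma\cross\alpha_q,
\qquad
\angle_\gamma(f\alpha_q,u)\ge34\ \text{ if }\gamma\cross f\alpha_q.
\end{equation}
The second inequality is the first one applied to $f^{-1}$.

\subsection{Choice of the next curve}

\begin{lem}\label{lem:reduced}
Every $N_j$-orbit of curves contains a curve that is $36$-reduced at all levels
$p<j$.
\end{lem}

\begin{proof}
Say that $\nu$ \emph{points to} a branch $P$ at an apex $\gamma$ if
$\gamma\cross\nu$ and $\angle_\gamma(\nu,v)\le35$ for some base curve $v$ of
$P$. Thus $\nu$ is $36$-reduced at level $p$ exactly when every branch of
$\Theta_p$ to which it points contains $o$.

Any two branches $P,P'$ of $\Theta_p$ to which $\nu$ points must meet. Suppose
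they do not, and let $\gamma,\gamma'$ be their apexes. If $\gamma=\gamma'$, we
contradict (W3), since $35+35<72$. Otherwise $\gamma'\notin P$ and
$\gamma\notin P'$. Then (W3) gives $\angle_\gamma(\nu,\gamma')\ge37$ and
$\angle_{\gamma'}(\nu,\gamma)\ge37$, contrary to the Behrstock inequality.

If $\nu$ points to a branch at $\gamma$ not containing $o$, then
$\angle_\gamma(u,\nu)\ge37$. By~\ref{lem:angles}(iv), there are finitely many
such $\gamma$. Each occurs at only one level. Indeed, an apex $\gamma$ of
$\Theta_p$ has $t_\gamma\in N_{p+1}\setminus N_p$, as one sees from the
homomorphism $N_{p+1}\to\Z$ that kills $N_p$ and sends $t_{\alpha_p}$ to $1$.
So if $\nu$ fails to be $36$-reduced at some level, there is a largest such
level $p$.

The branches of $\Theta_p$ that miss $o$ and to which $\nu$ points are finite
in number and meet pairwise, so they are nested. Let $P$ be the smallest, and
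let $fo$, $f\in N_{p+1}$, be its block adjacent to its apex. Every branch to
which $\nu$ points contains $fo$. For if it misses $o$, it contains $P$, and if
it contains $o$, it contains a geodesic from $o$ into $P$.

Hence $f^{-1}\nu$ is $36$-reduced at level $p$. It remains so at higher levels,
because $f\in N_{p+1}$. The largest level of failure has decreased, so the
process ends after finitely many steps.
\end{proof}

\begin{lem}
If $W_j\neq\cK$, some $\alpha_j\in\cK\setminus W_j$ satisfies {\rm(W1)} and
{\rm(W2)}.
\end{lem}

\begin{proof}
Take $\nu\in\cK\setminus W_j$ as in Lemma~\ref{lem:reduced}. In the set
$$F=\{\nu\}\cup\{\beta\in\cK\setminus W_j:\angle_\beta(u,\nu)>4\}$$
choose $\alpha=\alpha_j$ with $i(u,\alpha)$ minimal. We claim that for
$\gamma\in\cK$
\begin{equation}\label{eq:follow}
\angle_\gamma(u,\alpha)>2\quad\Longrightarrow\quad
\angle_\gamma(\alpha,\nu)\le2.
\end{equation}
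This is clear if $\alpha=\nu$. Otherwise the Behrstock inequality gives
$\angle_\alpha(u,\gamma)\le2$. Hence $\angle_\alpha(\gamma,\nu)>2$, and a
second application proves the claim.

Suppose that $\beta\in\cK\setminus W_j$ has $\angle_\beta(u,\alpha)>6$. Then
$\beta\in F$ by~\eqref{eq:follow}, and $i(u,\beta)<i(u,\alpha)$
by~\ref{lem:angles}(ii). This contradiction proves (W1).

Suppose that $\angle_\gamma(\alpha,v)\le33$ for a base curve $v$ separated from
$o$ by an apex $\gamma$. Then $\angle_\gamma(u,\alpha)\ge39$ by (W3). So
$\angle_\gamma(\nu,v)\le35$ by~\eqref{eq:follow}, contrary to the choice of
$\nu$. This proves (W2).
\end{proof}

\subsection{The amalgam}
In this subsection we write $\beta=\alpha_j$ and $H=H_j$.

\begin{lem}\label{lem:cross}
If $f\in N_j\setminus H$, then $f\beta\cross\beta$.
\end{lem}

\begin{proof}
Let $f$ be a counterexample of least height. If $f\in N_0$, then
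\ref{thm:structure}(i) for the system $\cK^u$ and the curve $\beta$ shows that
$f\in H$. So $f$ has apexes $\gamma_1,\dots,\gamma_m$ in some tree $\Theta_p$.

If $\gamma_s\perp\beta$, then $\tau_sf\in Hf$. If $\gamma_s\perp f\beta$, then
$\tau_sf\in fH$. In either case $\tau_sf$ is a lower counterexample. So each
$\gamma_s$ crosses both curves, and $\angle_{\gamma_s}(\beta,f\beta)\le1$.

Call an apex $\gamma$ of $\Theta_p$ \emph{remote} if
$\angle_\gamma(\beta,v)\ge33$ for all base curves $v$ of $\Theta_p$. A branch
at $\gamma_s$ misses $o$ or misses $fo$. By (W2) and its translate under $f$,
each of its base curves makes an angle of at least $34$ with $\beta$ or with
$f\beta$. It therefore makes an angle of at least $33$ with both. Thus
$\gamma_s$ and $f^{-1}\gamma_s$ are remote.

There is at most one remote apex. Suppose that $\gamma\neq\gamma'$ are both
remote, and let $v$ be a base curve separated from $\gamma$ by $\gamma'$. Then
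$\angle_\gamma(\gamma',v)\le2$ by (W3) and the Behrstock inequality, so
$\angle_\gamma(\beta,\gamma')\ge31$. Symmetrically
$\angle_{\gamma'}(\beta,\gamma)\ge31$, which is impossible.

It follows that $f$ fixes the vertex $\gamma=\gamma_1$. So $f=t_\gamma^eh$ with
$h\in f_0H_pf_0^{-1}\subset N(\cK_\gamma)$, and $e\ne0$ because
$f\notin N_p$. Lemma~\ref{lem:rot} now gives
$\angle_\gamma(\beta,f\beta)\ge100$, a contradiction.
\end{proof}

The next lemma is the main estimate. Modulo $H$, everything built so far
subtends a bounded angle at $\beta$, however many levels lie below $j$.

\begin{lem}\label{lem:descent}
Let $v_0$ be a curve of $N_ju$ or of $(N_j\setminus H)\beta$. Then
$\angle_\beta(u,hv_0)\le12$ for some $h\in H$.
\end{lem}

\begin{proof}
Call a pair $(f,v)\in N_j\times Hv_0$ \emph{admissible} in either of two cases:
\begin{itemize}
\item[(a)] $v=fu$;
\item[(b)] for some $q\le j$ we have $f\in N_q$, the curve $a=f\alpha_q$
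crosses $\beta$, and either $v=a$ or $\angle_a(\beta,v)>4$.
\end{itemize}
Admissible pairs exist, by Lemma~\ref{lem:cross}. In case (b) we have
$\angle_\beta(fu,a)\le6$ by (W1), since $f^{-1}\beta\notin W_q$. We also have
$\angle_\beta(a,v)\le2$ by the Behrstock inequality. So every admissible pair
satisfies $\angle_\beta(fu,v)\le8$.

Choose an admissible pair with $f$ of least height. It is enough to show that
$\angle_\beta(u,fu)\le4$. This is clear if $f\in N_0$. Otherwise let
$\gamma=f_0\alpha_p$ be the first apex of $f$, and put $\tau=\tau_1$. In case
(b) we have $p<q$, so $\tau\in N_q$.

If $\gamma\perp\beta$, then $\tau\in H$ and $(\tau f,\tau v)$ is a lower
admissible pair. In case (b), if $\gamma\perp a$, then $(\tau f,v)$ is a lower
admissible pair. So $\gamma$ crosses $\beta$, and in case (b) it crosses $a$.

By~\eqref{eq:red}, $\angle_\gamma(\beta,fu)\ge34$, whence
$\angle_\beta(\gamma,fu)\le2$. If $\angle_\gamma(\beta,u)>2$, then also
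$\angle_\beta(\gamma,u)\le2$, and we are done.

Suppose therefore that $\angle_\gamma(\beta,u)\le2$. We show that
$\angle_\gamma(\beta,v)>4$. This makes $(f_0,v)$ a lower admissible pair of
type (b), with $p$ and $\gamma$ in place of $q$ and $a$, which is a
contradiction.

In case (a) the inequality has just been proved. In case (b), \eqref{eq:red}
gives $\angle_\gamma(a,u)\ge34$, so $\angle_\gamma(a,\beta)\ge32$. This settles
the case $v=a$. If instead $\angle_a(\beta,v)>4$, the Behrstock inequality
gives $\angle_a(\gamma,\beta)\le2$. Hence $\angle_a(\gamma,v)>2$, and then
$\angle_\gamma(a,v)\le2$. Thus $\angle_\gamma(\beta,v)\ge30$.
\end{proof}

\begin{prp}
Conditions {\rm(W3)} and {\rm(W4)} hold at level $j$.
\end{prp}

\begin{proof}
By equivariance, it suffices to prove the bound $76$ at the apex $\beta$. Its
branches are indexed by the blocks $t_\beta^eN_j$, $e\in\Z$. In the branch with
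index $e$, a label within distance two of $\beta$ has the form $t_\beta^ev_0$,
with $v_0$ as in Lemma~\ref{lem:descent}. It therefore makes an angle of at
most $12$ with some $t_\beta^ehu$, $h\in H$. For $e\ne e'$,
Lemma~\ref{lem:rot} gives
$\angle_\beta(t_\beta^ehu,t_\beta^{e'}h'u)\ge100$. So labels in different
branches make an angle of at least $100-24=76$.

Now follow a geodesic starting at a vertex labelled $v$. Let
$\gamma_1,\gamma_2,\dots$ be the apexes that it meets after its starting point,
and put $\gamma_0=v$. We claim that $\angle_{\gamma_s}(v,\gamma_{s-1})\le2$.
This is trivial for $s=1$. If it holds for $s$, then
$\angle_{\gamma_s}(v,\gamma_{s+1})\ge74$, and the Behrstock inequality gives it
for $s+1$. Applying the claim from both sides of an apex yields the bound
$76-4=72$. This proves (W3).

An element in the kernel of the map to $N_{j+1}$ fixes $u$. If it moved $o$,
then $u$ would label two blocks separated by an apex, contrary to (W3). So it
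lies in $N_j$, and is therefore trivial.
\end{proof}

Every step adds a new curve to $W_j$. The construction thus stops at a
countable ordinal $\lambda$, and $N_\lambda=N$.

\subsection{Proof of Theorem~\ref{thm:structure}}

\subsubsection{Parts {\rm(i)} and {\rm(iii)}}
If $f\notin N_0$, then $\angle_\gamma(u,fu)\ge72$ at each apex $\gamma$ of $f$.
So $fu\cross u$, which proves (i).

Suppose that $f\in N_{j+1}$ fixes no vertex of $\Theta_j$ and has a positive
power $z$ that is a multitwist. Then $z$ translates along an axis, and the
geodesic from $o$ to $z^mo$ contains at least $m$ apexes. By (W3)
and~\ref{lem:angles}(iv), $i(u,z^mu)\ge(3/2)^m$. But $i(u,z^mu)$ grows at most
linearly in $m$ for a multitwist $z$. This completes the proof of (iii).

\subsubsection{Part {\rm(ii)}}
Let the given path have length $\ell<100$. Consider all paths obtained from it
by rotations, and all ways of writing their last vertex as $y=zfu$ with
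$f\in N$. Choose one with $f$ of least height. If $f\in N_0$, we are done.
Suppose that $f$ has height $(p,m)$. We shall derive a contradiction.

Every vertex of the path crosses every apex $\gamma_s$ of $f$. Otherwise a
rotation would replace $f$ by $\tau_sf$. We also recall that
$\angle_\gamma(fu,y)\le1$ for all $\gamma\in\cK$ crossing $fu$.

If $m\ge2$, Lemma~\ref{lem:add} for $\gamma_1$ and $\gamma_2$ gives
$\ell\ge72+71-5$, which is too large.

So $m=1$. Consider all rotated paths and all expressions of their last vertex
in the form
$$y=zfu,\qquad f=f_0\,t_{\alpha_p}^e\,h\,f_1,\qquad
f_0,f_1\in N_p,\quad h\in H_p,\quad e\ne0.$$
Choose one for which the pair formed by the heights of $f_0$ and $f_1$ is
lexicographically least. As before, all vertices cross the apex
$\gamma=f_0\alpha_p$. By (W3), $\angle_\gamma(u,fu)\ge76$. There are three
cases.

\emph{Case 1: $f_0,f_1\in N_0$.} Then $y=zt_\gamma^e(f_0hf_0^{-1})u$, and
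Lemma~\ref{lem:rot} gives $\ell\ge100$.

\emph{Case 2: $f_0\notin N_0$.} Let $\delta$ be the first apex of $f_0$, and
let $\tau$ be the corresponding power of $t_\delta$, so that $\tau f_0$ is
lower than $f_0$. If $\delta\perp\gamma$, then $f_0\in\tau f_0H_p$, and we can
replace $f_0$ by $\tau f_0$ at the cost of changing $h$. If some vertex of the
path does not cross $\delta$, a rotation replaces $f_0$ by $\tau f_0$. Both
contradict minimality, so $\delta$ crosses $\gamma$ and all the vertices.

By~\eqref{eq:red}, $\angle_\delta(u,\gamma)\ge34$. Hence
$\angle_\gamma(\delta,u)\le2$ and $\angle_\gamma(\delta,y)\ge76-2-1=73$.
Lemma~\ref{lem:add} gives $\ell\ge34+73-5=102$.

\emph{Case 3: $f_1\notin N_0$.} Let $\delta'$ be the first apex of $f_1$, with
corresponding element $\tau$. Put $r=f_0t_{\alpha_p}^eh$ and
$\delta=r\delta'$, and note that $r\alpha_p=\gamma$. If
$\delta'\perp\alpha_p$, then $\tau\in H_p$, and we can replace $f_1$ by
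$\tau f_1$ at the cost of changing $h$. If some vertex does not cross $\delta$,
rotation by $r\tau r^{-1}$ replaces $f_1$ by $\tau f_1$. So again $\delta$
crosses $\gamma$ and all the vertices.

By~\eqref{eq:red},
$\angle_\delta(\gamma,fu)=\angle_{\delta'}(\alpha_p,f_1u)\ge34$. Hence
$\angle_\delta(\gamma,y)\ge33$ and $\angle_\gamma(\delta,fu)\le2$, so
$\angle_\gamma(u,\delta)\ge74$. Lemma~\ref{lem:add} gives
$\ell\ge74+33-5=102$.

Each case contradicts $\ell<100$. \qed

\section{Homotopy type of the quotients}\label{sec:topology}

We now convert the chain of amalgams into a chain of weak homotopy
equivalences. The point is that $t_\alpha$ acts trivially on a convex subset of
$\bT$ onto which $\bT$ retracts equivariantly.

\subsection{The action on $\bT$}\label{ss:facts}
For $x\in\bT$, let $\sigma(x)$ be the multicurve pinched at $x$, and let
$\Delta_x$ be the group of multitwists on $\sigma(x)$. We use the following
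known facts.
\begin{itemize}
\item[(T1)] The space $\bT$ is the completion of $\cT$ in the Weil--Petersson
metric. It is a $\mathrm{CAT}(0)$ space on which $\Gamma$ acts by
isometries~\cite{Mas,Wol,Yam}.
\item[(T2)] The stabilizer $\Gamma_x$ contains $\Delta_x$ with finite index.
The point $x$ has arbitrarily small open $\Gamma_x$-invariant neighborhoods $U$
such that $fU\cap U=\emptyset$ for $f\notin\Gamma_x$.
\item[(T3)] One can choose $U$ so that $\Delta_x\bs U$ is the base
$B\subset\C^\xi$ of a Kuranishi family of the stable curve $x$, with the
following properties. If $\sigma(x)=\{\gamma_1,\dots,\gamma_r\}$, the singular
fibers lie over $z_1\cdots z_r=0$. The set $U\cap\cT$ is the universal covering
of the complement of this divisor, and $D_{\gamma_s}$ corresponds to a loop
around $z_s=0$.
\end{itemize}
For (T2) and (T3) see \cite[Ch.~XV, \S8]{ACG}, \cite{HK} and
\cite[\S\S5--6]{HV}.

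By (T2), $\Gamma_x$ is virtually $\Z^r$, so all its subgroups are finitely
generated. Also, a multitwist fixes $x$ exactly when the curves occurring in it
with nonzero exponent belong to $\sigma(x)$.

For a multicurve $\sigma$, the set $\bT^\sigma=\{x:\sigma\subset\sigma(x)\}$ is
thus the fixed set of a multitwist. It is nonempty, closed and convex. Moving
points along geodesics to their nearest points in $\bT^\sigma$ is a deformation
retraction~\cite[II.2.4]{BH}. It commutes with the stabilizer of $\sigma$.

\begin{lem}\label{lem:tree}
Let a subgroup $K\subset\Gamma$ act on a simplicial tree $\Theta$, endowed with
its path metric. Suppose that every stabilizer $K_x$, $x\in\bT$, fixes a
vertex. Then the projection $K\bs(\bT\times\Theta)\to K\bs\bT$ is a homotopy
equivalence.
\end{lem}

\begin{proof}
The quotient $K\bs\bT$ is metrizable. Choose on it a locally finite partition
of unity $(\phi_a)$ subordinate to the images of neighborhoods $U_a$ of points
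$x_a$, as in (T2). Choose a vertex $v_a$ fixed by $K_{x_a}$. For $y\in fU_a$,
$f\in K$, put $v_a(y)=fv_a$. This is well defined and locally constant on
$KU_a$.

Let $F(y)\in\Theta$ be the barycenter of the points $v_a(y)$ with weights
$\phi_a(y)$. The map $F$ is continuous and $K$-equivariant. Geodesics in
$\Theta$ give an equivariant deformation retraction of $\bT\times\Theta$ onto
the graph of $F$, and this retraction descends to the quotients.
\end{proof}

\subsection{Contractibility}

\begin{thm}\label{thm:contractible}
Let $\cK$ be a twist system and let $N=N(\cK)$. Then $N\bs\bT$ is weakly
contractible. The stabilizer in $N$ of a point $x$ is generated by the
$t_\gamma$ with $\gamma\in\cK\cap\sigma(x)$.
\end{thm}

\begin{proof}
Call a subgroup $K\subset N$ \emph{good} if it has two properties. First,
$K\bs\bT$ is weakly contractible. Second, every element of $K$ with a fixed
point in $\bT$ is a product of powers of the $t_\gamma$, with $\gamma$ ranging
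over a multicurve contained in $\cK$. By~\ref{ss:facts}, it suffices to prove
that $N$ is good.

We use induction on $\cK$. If $\cK$ is empty, the claim follows from (T1).
Otherwise choose $u$ crossing some curve of $\cK$, and take the chain $(N_j)$
of~\ref{thm:structure}(iii). The group $N_0=N(\cK^u)$ is good by induction. We
show by transfinite induction that every $N_j$ is good.

\emph{Successor step.} Write $\alpha=\alpha_j$, $H=H_j$ and
$H^+=H\times\langle t_\alpha\rangle$. Every element of a stabilizer
$(N_{j+1})_x$ has a positive power in $\Delta_x$, so it fixes a vertex of
$\Theta_j$. As the stabilizer is finitely generated, it has a common fixed
vertex~\cite[I.6.5]{Ser}.

By Lemma~\ref{lem:tree}, $N_{j+1}\bs\bT$ is homotopy equivalent to
$Y=N_{j+1}\bs(\bT\times\Theta_j)$. The space $Y$ maps to the segment
$N_{j+1}\bs\Theta_j=[0,1]$. The preimages of $[0,1)$, $(0,1)$ and $(0,1]$ are
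homotopy equivalent to the three terms of
$$N_j\bs\bT\longleftarrow H\bs\bT\longrightarrow H^+\bs\bT,$$
compatibly with the arrows. The last two spaces both retract by deformation
onto $H\bs\bT^\alpha$, since $t_\alpha$ acts trivially on $\bT^\alpha$. So the
right arrow is a homotopy equivalence. Therefore $N_j\bs\bT\to Y$ is a weak
equivalence, and $Y$ is weakly contractible.

An element of $N_{j+1}$ with a fixed point in $\bT$ is conjugate into $N_j$ or
into $H^+$. It remains to treat an element $ht_\alpha^e\in H^+$ fixing a point
$x$. It also fixes the nearest point $x'\in\bT^\alpha$, and hence so does $h$.
Since $N_j$ is good, $h$ is a product of powers of $t_\gamma$ with
$\gamma\in\cK\cap\sigma(x')$. As $\alpha\in\sigma(x')$, the same holds for
$ht_\alpha^e$.

\emph{Limit step.} The second property passes to unions. For the first, let
$j_1<j_2<\cdots$ be cofinal in the limit ordinal $j$. The cosets $fN_{j_s}$,
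$f\in N_j$, form a tree $\Theta$ in which $fN_{j_s}$ is joined to
$fN_{j_{s+1}}$. Its quotient by $N_j$ is a ray. Each $(N_j)_x$ is finitely
generated, so it lies in some $N_{j_s}$, and Lemma~\ref{lem:tree} applies.

A compact subset of $N_j\bs(\bT\times\Theta)$ lies over an initial segment of
the ray, ending at some vertex $s$. The preimage of this segment retracts by
deformation onto $N_{j_s}\bs\bT$, which is weakly contractible. Hence so is
$N_j\bs\bT$.
\end{proof}

\section{Complex structure and applications}\label{sec:complex}

In this section the twist system $\cK$ consists of all curves. We put
$N=N(\cK)$ and $X=N\bs\bT$. A subgroup $G$ as in the main theorem defines such
a system, with $k=k_G$ and $N=N_G$.

\subsection{The global chart}

\begin{prp}\label{prp:manifold}
The space $X$ is a contractible complex manifold. Let $G\subset\Gamma$ be a
subgroup that contains $N$ and preserves $k$. Then $G/N$ acts on $X$
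holomorphically and properly discontinuously. If $G$ has finite index and
$k=k_G$, the quotient orbifold is $[G\bs\bT]$.
\end{prp}

\begin{proof}
Let $x$, $U$ and $B$ be as in (T3), and put $k_s=k_{\gamma_s}$. By
Theorem~\ref{thm:contractible}, the stabilizer $N_x$ is generated by the
$D_{\gamma_s}^{k_s}$. In particular $N$ acts freely on $\cT$. By (T2),
$V=N_x\bs U$ is an open subset of $X$.

The map $V\to B$ is the branched covering given by $z_s=w_s^{k_s}$ for
$s\le r$. Indeed, the two coverings agree off the divisor, by (T3). In
Fenchel--Nielsen coordinates $V$ is a topological manifold whose boundary locus
is a union of submanifolds of codimension two. So both coverings are the
completion of the same unbranched one.

Thus $V$ is a complex manifold. These charts are holomorphically compatible on
$N\bs\cT$, and hence everywhere, by Riemann's extension theorem. For the same
reason $G/N$ acts holomorphically. The manifold $X$ is weakly contractible by
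Theorem~\ref{thm:contractible}, so it is contractible.

The group $G/N$ acts by isometries of the quotient metric. The translates of
$V$ are equal or disjoint, and the stabilizer of $V$ is the finite group
$G_x/N_x$. So the action is properly discontinuous, and the pairs $(V,G_x/N_x)$
form an atlas of the quotient orbifold.

For $G$ of finite index and $k=k_G$, these are the charts
of~\cite[\S6.2]{HV}, where $N_x$ is denoted by $\Gamma_0'$ and $G_x$ by
$A_{Q,G}$. In both constructions the charts are glued by the maps that come
from the open suborbifold $[G\bs\cT]$. The two orbifolds therefore coincide.
\end{proof}

\begin{prp}\label{prp:strata}
For every multicurve $\sigma$, the image of $\bT^\sigma$ in $X$ is a
contractible closed submanifold of codimension $|\sigma|$.
\end{prp}

\begin{proof}
Let $\cK^\sigma$ be the system of curves crossing no component of $\sigma$.
Suppose that $f\in N$ and that $f\bT^\sigma$ meets $\bT^\sigma$. Then
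$f\sigma\cup\sigma$ is a multicurve. Applying~\ref{thm:structure}(i) to the
components of $\sigma$ in turn, we get $f\in N(\cK^\sigma)$, so $f$ fixes
$\sigma$.

It follows that the image of $\bT^\sigma$ meets each chart $V$ in at most one
coordinate subspace. It is therefore a closed submanifold, and it is
homeomorphic to $N(\cK^\sigma)\bs\bT^\sigma$. The latter is a deformation
retract of $N(\cK^\sigma)\bs\bT$, which is weakly contractible by
Theorem~\ref{thm:contractible}.
\end{proof}

\subsection{Aspherical projective manifolds}

\begin{thm}\label{thm:aspherical}
Every finite index subgroup $G\subset\Gamma$ contains a finite index subgroup
$G'$ such that $[G'\bs\bT]$ is an aspherical projective manifold. For $g\ge2$
one can choose $G'$ so that the universal covering is also Stein and
diffeomorphic to $\R^{2\xi}$.
\end{thm}

\begin{proof}
The group $\Gamma$ is residually finite~\cite{Gro} and has finitely many
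conjugacy classes of Dehn twists. So some finite index normal subgroup $G_1$
contains no $D_\alpha^e$ with $0<e<600$. By~\cite[\S7.2]{HV}, there is a finite
index subgroup $G'\subset G\cap G_1$ such that $Y=[G'\bs\bT]$ is a manifold. It
is finite over $\bM_{g,n}$, hence projective. We have $k_{G'}\ge600$. By
Proposition~\ref{prp:manifold}, $Y$ is the quotient of the contractible
manifold $X_{G'}$ by a free action, so it is aspherical.

Let $g\ge2$. By \cite[\S1.5 and \S2.1]{EF2}, the orbifold with constant
ramification $7$ has a connected finite \'etale covering $Y_0$ that is a
manifold, and the universal covering $\wt Y_0$ is Stein. By uniqueness of
normalization, $Y_0=G_0\bs\bT$ for some finite index subgroup $G_0$. Choose
$G'$ inside $G\cap G_1\cap G_0$. Then $Y\times_{Y_0}\wt Y_0$ is finite over
$\wt Y_0$, so it is Stein. The manifold $X_{G'}$ is an unramified covering of
each of its components, so it is Stein as well.

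Consequently $X_{G'}$ has an exhausting Morse function $\psi$ with all indices
at most $\xi$. For a regular value $c$, the manifold $X_{G'}$ is obtained from
$\{\psi\ge c\}$ by attaching cells of dimension at least $\xi\ge3$. So these
sets are simply connected. A contractible open manifold of dimension at least
five that is simply connected at infinity is diffeomorphic to a Euclidean
space~\cite{Sta}.
\end{proof}

\subsection{Proof of the corollary}
Apply Proposition~\ref{prp:manifold} with constant $k$ and $G=\Gamma$. The
group $Q=\Gamma/\Gamma[k]$ acts smoothly and properly on the contractible
manifold $X$, preserving orientation, and the quotient is the compact space
$\bM_{g,n}$.

Choose an invariant triangulation. Its rational chain complex is a finite
resolution of $\Q$ by finitely generated projective $\Q Q$-modules, because the
stabilizers are finite. Computing with this resolution gives
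$$H^*(Q;\Q)=H^*(\bM_{g,n};\Q),\qquad H^*(Q;\Q Q)=H^*_c(X;\Q).$$
The last group is $\Q$ in degree $2\xi$ and vanishes in other degrees. \qed

\subsection{Small exponents}

\begin{prp}\label{prp:small}
If $g\ge1$ and $k\le5$, then $H_2(\Gamma[k]\bs\bT;\Q)\neq0$.
\end{prp}

\begin{proof}
Choose a multicurve $\sigma$ whose complement consists of a one-holed torus and
pairs of pants. Then $\bT^\sigma$ is a copy of $\bT_{1,1}$. The $k$-th powers
of the twists supported in the torus generate a subgroup of $\Gamma[k]$.
By~\ref{ss:torus}, the quotient of $\bT^\sigma$ by this subgroup is a Riemann
sphere. The sphere maps to $\Gamma[k]\bs\bT$, and the composite map to the
projective variety $\bM_{g,n}$ is holomorphic and nonconstant. It therefore
represents a nonzero rational homology class.
\end{proof}

\end{document}
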